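\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}

\begin{document}

\title{\bf Focusing and Self--similar Blow Up for the Critical Long--wave Unstable Thin Film Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the finite--time singularities of nonnegative strong solutions of $h_t=-(hh_{xxx})_x-(h^3h_x)_x$, on the line or the circle, with no assumption on symmetry, size or blow--up rate. Blow up occurs at finitely many points, and a Dirac mass forms at each of them. At a point where the dissipation is infinite, the solution grows like $(T-t)^{-1/5}$ and, in similarity variables, converges in $H^1$ to a connected set of compactly supported self--similar profiles. At any other blow--up point the mass is an integer multiple of the critical mass $M_c$. If the energy is negative and the total mass is at most $2M_c$, there is exactly one blow--up point and it is of the self--similar kind. The limit is a single profile whenever the concentrated mass is at most $\frac65M_c$.
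\end{abstract}

\textbf{keywords:} fourth-order degenerate parabolic equations, thin liquid films, finite--time blow--up, self--similarity, critical mass, monotonicity formula

\section{Introduction}

Once a parabolic equation is known to develop singularities, one asks where they occur, how fast they grow and what shape they take. For the subcritical semilinear heat equation, Giga and Kohn \cite{GK1,GK2,GK3} proved that blow up occurs at the self--similar rate, that the rescaled solution converges to a self--similar one, and that the limit at a blow--up point is nontrivial. For fourth--order equations, most of the evidence for such behaviour is formal or numerical.

The long--wave unstable thin film equations
\begin{equation}\label{family}
h_t=-(h^nh_{xxx})_x-(h^mh_x)_x,\qquad h\geqslant0,
\end{equation}
model a viscous film in which surface tension competes with a destabilizing force. Bertozzi and Pugh \cite{BP1} identified $m=n+2$ as the critical balance, and their simulations suggested focusing singularities. In \cite{BP2} they took $n=1$, $m\geqslant3$, and constructed solutions that blow up in finite time from compactly supported data of negative energy. Chugunova, Pugh and Taranets \cite{CPT} announced an extension to a range of exponents with $0<n<2$, and Bian \cite{Bian} recently found a sharp threshold for $n=1$, $m>3$. These works use second moments to reach a contradiction, so they do not describe the singularity; the question of focusing is left open in \cite{CPT}. A mass concentration result was later obtained by Chugunova and Taranets \cite{CT}.

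We study the critical equation with linear mobility,
\begin{equation}\label{eq}
h_t=-(hh_{xxx})_x-(h^3h_x)_x .
\end{equation}
It conserves the mass $M=\int h$ and dissipates the energy $\E(h)=\int(\frac12h_x^2-\frac1{12}h^4)$. The sharp inequality of Sz.-Nagy \cite{Nagy} states that
\begin{equation}\label{nagy}
\E(u)\geqslant\frac12\Bigl(1-\frac{\|u\|_1^2}{M_c^2}\Bigr)\int u_x^2
\quad\text{for }u\in H^1\cap L^1(\R),\qquad M_c=2\pi\sqrt{2/3}.
\end{equation}
Global solutions exist when $M<M_c$ \cite{WBB,LW}, and there are data of negative energy for every $M>M_c$.

Witelski, Bernoff and Bertozzi \cite{WBB} identified this critical mass. Their computations and asymptotics suggest that blow up is governed by solutions
\begin{equation}\label{ss}
h(x,t)=(T-t)^{-1/5}\,U\bigl((x-x_0)/(T-t)^{1/5}\bigr)
\end{equation}
with $U$ compactly supported. Slep\v{c}ev and Pugh \cite{SP} proved that there are families of such profiles with any number of local maxima; see also \cite{EGK}. Slep\v{c}ev \cite{S} proved that those with one maximum are linearly stable and the others are unstable. To our knowledge, neither the rate $(T-t)^{-1/5}$ nor convergence to \eqref{ss} has been proved for the nonlinear problem, even for data close to a profile.

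\subsection*{Outline of results}

Theorem \ref{T1} shows that every blow up of \eqref{eq} focuses into finitely many Dirac masses. Theorem \ref{T2} shows that each singularity which dissipates an infinite amount of energy is asymptotically self--similar. The only alternative is a collapse, on a scale $o(\sqrt{T-t})$, of a mass that is exactly a multiple of $M_c$. In particular, logarithmic corrections to the rate in \eqref{ss} never occur. Theorem \ref{T3} excludes the alternative when the energy is negative and $M\leqslant2M_c$.

The main difficulty is that \eqref{eq} has steady droplets of mass $M_c$ and zero energy at every scale. The energy therefore does not control the height, and a droplet might contract while slowly shedding its excess mass. To exclude this we localize the self--similar energy $\E(H)-\frac1{10}\int y^2H$ of \cite{WBB,S}. We show that it remains monotone when the cutoff is placed at any radius outside the concentrating core, even one far below the self--similar scale (Lemma \ref{mono}). The cutoff error is controlled by a trace inequality which holds because of the presence of the core (Lemma \ref{trace}).

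The passage from a small--mass estimate to finitely many Dirac masses follows a scheme used in chemotaxis \cite{SS}. Weighted moments were combined with Hardy inequalities for thin films by Fischer \cite{F}.

Two questions remain open. We do not know whether the second alternative of Theorem \ref{T2} ever occurs. Also, for concentrated masses above $\frac65M_c$ we prove convergence to a connected set of profiles, but not that this set is a point.

\section{Strong solutions}

Let $\Omega$ be $\R$ or a circle. From now on the letters $m,n$ no longer denote the exponents in \eqref{family}. For $u\geqslant0$ define the energy density, the velocity and the tension by
$$
e=\tfrac12u_x^2-\tfrac1{12}u^4,\qquad v=u_{xxx}+u^2u_x,\qquad
\tau=uu_{xx}-\tfrac12u_x^2+\tfrac14u^4,
$$
with $v=\tau=0$ on $\{u=0\}$. We write $\tau[u]$, and so on, when the function needs to be specified.

\begin{definition}[strong solution]
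A continuous function $h\geqslant0$ on $\Omega\times(0,T)$ is a strong solution if it is smooth on $\mathcal P=\{h>0\}$, satisfies $h_t+(hv)_x=0$ in distributions, and for every $T'<T$
$$
h\in L^\infty(0,T';H^1\cap L^1(\Omega))\cap L^2(0,T';H^2(\Omega)),\qquad
\sqrt h\,h_{xxx}\in L^2(\mathcal P\cap\{t<T'\}).
$$
It blows up at $T<\infty$ if $\limsup_{t\to T}\|h(\cdot,t)\|_\infty=\infty$.
\end{definition}

This is the usual class of zero contact angle solutions produced by the Bernis--Friedman regularization \cite{BF,BBD,BP2,CPT}. We use neither uniqueness nor the way a solution was constructed. Since $hv\in L^1(\Omega\times(0,T'))$,
\begin{equation}\label{weak}
\frac d{dt}\int\phi h=\int\phi'hv\qquad\text{for bounded Lipschitz }\phi .
\end{equation}
In particular the mass $M$ is constant. Put $\beta=1/5$ and $\ell=(T-t)^{\beta}$.

\begin{definition}[profile]
A profile is a nonnegative $U\in C^1(\R)$ whose positivity set is a nonempty bounded interval $(y_-,y_+)$, on which $U$ is smooth and $U'''+U^2U'=-\beta y$.
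\end{definition}

Each profile gives a solution \eqref{ss}.

\section{Main results}

In all three theorems, $h$ is a strong solution of mass $M$ that blows up at $T$.

\begin{theorem}[Focusing]\label{T1}
There are a finite nonempty set $S=\{x_j\}\subset\Omega$, masses $M_j\geqslant M_c$ and a function $f\in L^1(\Omega)\cap C(\Omega\setminus S)$ such that, as $t\to T$,
$$
h(\cdot,t)\rightharpoonup f+\sum_jM_j\delta_{x_j}
$$
as measures, and $h(\cdot,t)\to f$ uniformly outside every neighbourhood of $S$.
\end{theorem}

\begin{theorem}[Classification of singularities]\label{T2}
Let $x_j\in S$, let $r_0>0$ be small, and put
$$
H(y,s)=\ell\,h(x_j+\ell y,t),\quad s=-\log(T-t),\qquad
\mathcal D_j=\int_0^T\!\!\int_{|x-x_j|<r_0}hv^2\,dx\,dt .
$$
\begin{enumerate}
\item[(A)] If $\mathcal D_j=\infty$, then $M_j>M_c$ and there is a nonempty set $\mathcal A$ of profiles, compact and connected in the uniform norm, such that
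$$
\lim_{s\to\infty}\ \inf_{U\in\mathcal A}\|H(\cdot,s)-U\|_{H^1(|y|<r_0/\ell)}=0 .
$$
All $U\in\mathcal A$ have mass $M_j$ and the same negative energy. In particular, for $t$ near $T$,
$$
c\,(T-t)^{-1/5}\leqslant\max_{|x-x_j|\leqslant r_0}h(x,t)\leqslant C\,(T-t)^{-1/5}
$$
with $c>0$. If $M_j\leqslant\frac65M_c$, then $\mathcal A$ consists of one profile.
\item[(B)] If $\mathcal D_j<\infty$, then $M_j$ is an integer multiple of $M_c$, and for every $\delta>0$ the mass of $h(\cdot,t)$ in $\{|x-x_j|<\delta\sqrt{T-t}\}$ tends to $M_j$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Self--similar blow up]\label{T3}
Suppose that $M\leqslant2M_c$ and that $\E(h(\cdot,t))<0$ for some $t\in(0,T)$. Then $S$ is a single point, and alternative (A) holds there.
\end{theorem}

Theorem \ref{T3} applies to the blow--up solutions of \eqref{eq} constructed in \cite{BP2}, for all compactly supported data of negative energy and mass at most $2M_c$.

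\section{A priori estimates}

The lemmas of this section are proved in Appendix \ref{app}.

\subsection{Estimates at a fixed time}

Call $u\geqslant0$ \emph{admissible} if $u\in H^2\cap L^1$, $u$ is smooth on $\{u>0\}$ and $\int uv^2<\infty$. A strong solution is admissible at almost every time. For an interval $I$ let
$$
m_I=\int_Iu,\qquad D_I=\int_Iuv^2,\qquad\Delta_I=|I|^{-1}+D_I^{1/8},
$$
and let $cI$ be the concentric interval of length $c|I|$. The rescaling $u\mapsto ru(r\,\cdot)$ preserves mass. It multiplies $v$ and $\tau$ by $r^4$, the integrals of $e$ and $\tau$ by $r^3$, and the dissipation $D$ by $r^8$.

On $\{u>0\}$ define $k=u''+\frac13u^3$, $\rho=(u'^2+\frac16u^4)^{1/2}$, and a Pr\"ufer--type angle $\theta\in(0,\pi)$ by $\cot\theta=\sqrt6\,u'/u^2$. Direct calculation gives
\begin{gather}
\tau'=uv,\qquad k'=v,\qquad ku=\tau+\tfrac12\rho^2,\qquad\rho\rho'=ku',\label{ids}\\
\theta'=\omega u\Bigl(1-\frac{2\tau}{3\rho^2}\Bigr),\qquad\omega=\sqrt{3/8}=\pi/M_c.\label{angle}
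\end{gather}
If $\phi$ is bounded and $\phi''$ is a compactly supported finite measure, integration by parts gives
\begin{equation}\label{virial}
\int\phi\tau=-3\int\phi e+\frac12\int\phi''u^2
=-\frac32\int\phi u'^2+\frac14\int\phi u^4+\frac12\int\phi''u^2 .
\end{equation}

\begin{lemma}\label{basic}
Let $u$ be admissible.
\begin{enumerate}
\item[(a)] $\tau$ is locally absolutely continuous on the whole domain, and $\tau'=uv$.
\item[(b)] Let $I=[x_1,x_2]$, $A=u(x_2)=2u(x_1)>0$ and $K\geqslant0$. If $A/2\leqslant u\leqslant A$ and $\tau\geqslant-K$ on $I$, then
$$
\frac12\leqslant\frac{u'(x_2)|I|}A+\frac{m_I^2}2+\frac{K|I|^2}{A^2}.
$$
\end{enumerate}
\end{lemma}

\begin{lemma}\label{static}
Let $u$ be admissible and let $I$ be a bounded interval.
\begin{enumerate}
\item[(a)] $\inf_I|\tau|\leqslant C(m_I^2+m_I^4)|I|^{-4}$.
\item[(b)] If $m_I\leqslant M$, then $\sup_I|\tau|\leqslant C_M\Delta_I^4$ and $\int_I|\tau|\leqslant C_M\Delta_I^3$.
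\item[(c)] If $m_{3I}\leqslant\frac12$ and $\Delta=\Delta_{3I}$, then $u\leqslant C\Delta$ and $|u'|\leqslant C\Delta^2$ on $I$, and
$$
\int_Iu|v|\bigl(|u''|+u^3+\Delta|u'|\bigr)\leqslant C\Delta^7 .
$$
\end{enumerate}
\end{lemma}

Recall the Gagliardo--Nirenberg inequality $\int_Iu^4\leqslant Cm_I^2\int_Iu'^2+Cm_I^4|I|^{-3}$. Suppose that $0\leqslant\phi\leqslant1$ and that each set $\{\phi>c\}$, $0<c<1$, is an interval of length at least $r$. Applying the inequality on these intervals and integrating in $c$, we find an absolute $\eps_0\in(0,\frac12]$ such that, for nonnegative $u\in H^1$,
\begin{equation}\label{GN}
\int_{\{\phi>0\}}u\leqslant\eps_0\quad\Longrightarrow\quad
\int\phi u^4\leqslant\int\phi u'^2+r^{-3},\quad\int\phi e\geqslant\frac14\int\phi u'^2-r^{-3}.
\end{equation}

\subsection{Local energy estimate}

\begin{lemma}\label{energy}
Let $h$ be a strong solution and let $\chi\in C^2(\Omega)$ be bounded together with its derivatives. Then $\int\chi e$ is locally absolutely continuous on $(0,T)$, and
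\begin{equation}\label{locen}
\frac d{dt}\int\chi e=-\int\chi hv^2-\int hv\bigl(\chi'(2h_{xx}+\tfrac13h^3)+\chi''h_x\bigr).
\end{equation}
\end{lemma}

\begin{lemma}\label{epsreg}
Let $I$ be an interval of length $2r$, and suppose that $\int_{2I}h\leqslant\eps_0$ for all $t\in[t_1,t_2]\subset(0,T)$. Then
$$
\int_Ih_x^2(x,t_2)\,dx+\int_{t_1}^{t_2}\!\!\int_Ihv^2
\leqslant C\int_{2I}h_x^2(x,t_1)\,dx+Cr^{-3}+C(t_2-t_1)r^{-8}.
$$
\end{lemma}

\section{Focusing}

\subsection{Proof of Theorem \ref{T1}}

Here we prove the theorem with $M_j\geqslant\eps_0$. The bound $M_j\geqslant M_c$ will follow from Theorem~\ref{T2}.

Fix $t_0\in(0,T)$ and let $Z(t)=\int_{t_0}^t\int hv^2$. By Lemma \ref{energy} and \eqref{virial}, $Z(t)=\E(h(t_0))+\frac13\int\tau$. Lemma \ref{static}(b) gives $Z\leqslant C(1+(Z')^{3/8})$ almost everywhere. Once $Z\geqslant2C$ we therefore have $(Z^{-5/3})'\leqslant-c$, and so
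\begin{equation}\label{Z}
Z(t)\leqslant C\ell(t)^{-3}.
\end{equation}
For any nonnegative, nondecreasing, locally absolutely continuous $Y$, the Cauchy--Schwarz inequality on dyadic time intervals shows that
\begin{equation}\label{dyadic}
Y\leqslant a\ell^{-3}\text{ on }[t,T)\quad\Longrightarrow\quad\int_t^T\sqrt{Y'}\leqslant7\sqrt a\,\ell(t).
\end{equation}
Combining this with \eqref{weak}, we get $|\int\phi\,(h(t')-h(t))|\leqslant C\|\phi'\|_\infty\ell(t)$ for $t_0\leqslant t<t'<T$. Hence the measures $h(t)\,dx$ are tight and converge to a measure $\mu$ of mass $M$.

Let $S=\{x:\mu(\{x\})\geqslant\eps_0\}$, a finite set. Each $x\notin S$ has a neighbourhood in which the mass stays below $\eps_0$ for $t$ near $T$. By Lemma \ref{epsreg}, on a smaller neighbourhood $h$ is bounded in $H^1$ and has finite dissipation up to time $T$. On the line, tightness makes the $H^1$ bound uniform over unit intervals near infinity. Thus $h(t)$ converges uniformly outside each neighbourhood of $S$ to a function $f$, bounded there, and $\mu=f+\sum M_j\delta_{x_j}$. Since $h$ blows up, $S\neq\emptyset$. \qed

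\subsection{Localization at a blow--up point}\label{local}

Fix a point of $S$, translate it to $0$, and call its mass $M_0$. Let $\eps_1\leqslant\eps_0/2$ be the absolute constant of Lemma \ref{core} below. Take $r_0$ so small that $\mu([-4r_0,4r_0]\setminus\{0\})<\eps_1/2$. Increase $t_0$ so that $\int_{-4r_0}^{4r_0}h\leqslant M_0+\eps_1/2$ for $t\geqslant t_0$. Let $\chi$ be smooth, even and nonincreasing in $|x|$, equal to $1$ on $[-r_0,r_0]$ and to $0$ outside $[-2r_0,2r_0]$. We use the same letter for $\chi$ in rescaled variables. Set
$$
Y(t)=\int_{t_0}^t\!\int\chi hv^2,\qquad\lambda(t)=\int_t^T\sqrt{Y'} .
$$
By \eqref{Z} and \eqref{dyadic}, $Y\leqslant C\ell^{-3}$ and $\lambda\leqslant C\ell$.

Near $\{r_0\leqslant|x|\leqslant2r_0\}$ the solution is bounded and has small mass and finite dissipation. So alternative (A) is the case $Y(T)=\infty$. Moreover, by Lemma \ref{static}(c), the last term of \eqref{locen} is integrable up to $T$. Together with \eqref{virial} this gives
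\begin{equation}\label{EY}
\int\chi e=-Y+O(1),\qquad\int\chi\tau=3Y+O(1).
\end{equation}
Taking $\phi=(1-|x|/r)_+$ in \eqref{weak} yields
\begin{equation}\label{lower}
\int_{-r}^rh(x,t)\,dx\geqslant M_0-\sqrt M\,\lambda(t)/r\qquad(0<r\leqslant r_0).
\end{equation}
Consequently
\begin{equation}\label{sep}
\int_{r<|x|<4r_0}h\leqslant\eps_1<\int_{-r}^rh
\qquad\text{if }\ 2\sqrt M\,\lambda(t)/\eps_1\leqslant r\leqslant r_0 .
\end{equation}

\section{A monotonicity formula}

\subsection{Trace estimate}

The next two lemmas concern a film whose velocity is close to $-bx$. It is essential that their constants do not depend on $b$.

\begin{lemma}\label{core}
There are absolute constants $\sigma\in(0,\frac14]$, $\eps_1\in(0,\eps_0/2]$, $L_0$ and $C$ with the following property. Let $u$ be admissible, $b>0$, $L\geqslant L_0$ and $A=u(1)$. If
$$
\int_\sigma^Lu\leqslant\eps_1<\int_{-\sigma}^\sigma u
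\qquad\text{and}\qquad u(x)\leqslant Ax^{1/4}\ \text{ on }[1,L],
$$
then $bA^2\leqslant C\int_{-1}^Lu(v+bx)^2$.
\end{lemma}

\begin{proof}
Write $\xi=v+bx$ and $G=\int_{-1}^Lu\xi^2$. Suppose that $G<\delta^2bA^2$, where $\delta$ is a small absolute constant. We show that $u$ is then small on $[-\sigma,\sigma]$, contrary to the hypothesis.

\emph{Step 1: the tension on $[\frac12,1]$.} The mass in $[1,L]$ is at most $\min\{1,AL^{5/4}\}$. By Lemma \ref{static}(a), there is a point of $[1,L]$ where $|\tau|\leqslant CA^2L^{-3/2}\leqslant\delta^2A^2$, provided $L_0$ is large in terms of $\delta$. For $x\geqslant\frac12$ we have $\tau'=u(\xi-bx)\leqslant u\xi^2/b-bu/4$. Hence
\begin{equation}\label{step1}
\tau(x)\geqslant\frac b4\int_x^1u-2\delta^2A^2\qquad(\tfrac12\leqslant x\leqslant1).
\end{equation}

\emph{Step 2: a continuation criterion.} Let $x_0=\inf\{x\in[-\sigma,1]:u>A/2\text{ on }[x,1]\}$. We claim that
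\begin{equation}\label{crit}
\tau\geqslant-A^2/100\text{ on }[x_0,1]\quad\text{and}\quad\int_{x_0}^1u\leqslant\tfrac14
\qquad\Longrightarrow\qquad x_0=-\sigma .
\end{equation}
Otherwise $u(x_0)=A/2$. Let $x_2$ maximize $u$ on $[x_0,1]$. Since $u'(1)\leqslant A/4$, we have $u'(x_2)\leqslant u(x_2)/4$. Let $x_1\in[x_0,x_2)$ be the last point where $u=u(x_2)/2$. As $x_2-x_1\leqslant\frac54$, Lemma \ref{basic}(b) gives $\frac12\leqslant\frac5{16}+\frac1{32}+\frac1{64}$, which is false. This proves \eqref{crit}.

If $x_0\geqslant\frac12$, the hypotheses of \eqref{crit} would hold by \eqref{step1}. Therefore $x_0<\frac12$, and $m:=\int_{1/2}^1u$ satisfies $A/4\leqslant m\leqslant\eps_1$.

\emph{Step 3: an upper bound on $[x_0,1]$.} We have $\int_{x_0}^1|\xi|\leqslant(5G/(2A))^{1/2}\leqslant\delta(b+A)$. Since $k'=\xi-bx$, there is a constant $\kappa$ such that
\begin{equation}\label{kode}
\bigl|u''+\tfrac13u^3-\kappa+\tfrac12bx^2\bigr|\leqslant4\delta\Lambda\ \text{ on }[x_0,1],
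\qquad\Lambda:=|\kappa|+b+m .
\end{equation}
Minimizing $u+512\,m(x-\frac34)^2$ on $[\frac12,1]$ gives an interior point where $u+|u'|\leqslant Cm$. By \eqref{ids}, $|\rho'|\leqslant|k|\leqslant C\Lambda$. It follows that $|u'|+u^2\leqslant C\Lambda$ on $[x_0,1]$, and then that $u\leqslant C\Lambda$ there. Now test \eqref{kode} against two fixed functions in $C_c^2(\frac12,1)$ dual to $1$ and $x^2$:
$$
|\kappa|+b\leqslant C\bigl(m+m\sup u^2+\delta\Lambda\bigr)\leqslant Cm+C(\eps_1+\delta)\Lambda .
$$
For small $\eps_1$ and $\delta$ we obtain $u\leqslant C_1m$ on $[x_0,1]$. Here $C_1\geqslant1$ does not depend on $\sigma,\delta,\eps_1$ or $L$.

\emph{Step 4: conclusion.} For $x\in[x_0,\frac12]$, integrate $\tau'=u(\xi-bx)$ from $x$ to $\frac12$ and use \eqref{step1}:
$$
\tau(x)\geqslant\tfrac14bm-2\delta^2A^2-(C_1mG)^{1/2}-C_1\sigma^2bm
\geqslant\bigl(\tfrac18-C_1\sigma^2\bigr)bm-2(1+C_1)\delta^2A^2 .
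$$
Take $\sigma=1/(4C_1)$, $2(1+C_1)\delta^2\leqslant1/100$ and $\eps_1\leqslant1/(5C_1)$. Then \eqref{crit} applies, so $x_0=-\sigma$. Thus $\int_{-\sigma}^\sigma u\leqslant2\sigma C_1m<\eps_1$, a contradiction.
\end{proof}

\begin{lemma}\label{trace}
There are absolute constants $L\geqslant2$ and $C$ such that, if $u$ is admissible, $b>0$ and $\int_\sigma^{L^2}u\leqslant\eps_1<\int_{-\sigma}^\sigma u$, then
$$
\max_{[1,2]}u^2\leqslant\int_1^{L^2}(x-1)u'^2+\frac Cb\int_{-L^2}^{L^2}u(v+bx)^2 .
$$
\end{lemma}

\begin{proof}
Let $B=\max_{[1,2]}u$ and let $z$ maximize $x^{-1/4}u(x)$ on $[1,L^2]$. Then $u(z)\geqslant(z/2)^{1/4}B$. If $z>L$, the Cauchy--Schwarz inequality gives
$$
\bigl((z/2)^{1/4}-1\bigr)^2B^2\leqslant(u(z)-u(2))^2\leqslant\log z\int_2^z(x-1)u'^2 .
$$
This suffices once $L\geqslant L_0$ is fixed large enough. If $z\leqslant L$, apply Lemma \ref{core} to $zu(z\,\cdot)$ with $bz^5$ in place of $b$. This bounds $u(z)^2$, and hence $B^2$, by the last term.
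\end{proof}

\subsection{The localized self--similar energy}

We define a truncation $g$ of the function $x$. It depends on a small absolute constant $\eta\leqslant L^{-2}$ and a large absolute constant $N\geqslant1+1/\eta$, chosen in that order below. Fix $0\leqslant\varphi\in C_c^\infty(1,2)$ with $\int\varphi=1$, and put
$$
W_1=\min\{1,\eta(|x|-1)_+\},\qquad
W_2=\Bigl(1+\frac1{2\eta}\Bigr)\frac1N\,\varphi\Bigl(\frac{|x|}N\Bigr),\qquad W=W_1+W_2 .
$$
For $N$ large, $W\leqslant2W_1$. Let $g$ be odd with $g'=1-W$. Then $g=x$ on $[0,1]$, $0<g<x$ on $(1,N]$, $0\leqslant g\leqslant x$ for $x\geqslant0$, and $g=0$ for $x\geqslant2N$. For $R>0$ set
$$
g_R(y)=Rg(y/R),\qquad\psi_R(y)=\int_{|y|}^\infty g_R .
$$
Thus $0\leqslant\psi_R\leqslant\psi_R(0)=R^2\psi_1(0)$, and $\psi_R=\psi_R(0)-y^2/2$ on $[-R,R]$.

In the setting of Section \ref{local}, the rescaled solution satisfies $H_s+(H(V+\beta y))_y=0$, where $V=v[H]$. Define
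\begin{gather*}
a(s)=\ell^3Y(t),\qquad F_R(s)=-a(s)+C_0\ell^3+\beta\int\psi_RH,\\
Q_R(s)=\int\chi H(V+\beta g_R)^2+\beta^2\int g_R\,(y-g_R)H .
\end{gather*}
Both integrands in $Q_R$ are nonnegative, and
\begin{equation}\label{aode}
a'=-3\beta a+\int\chi HV^2 .
\end{equation}

\begin{lemma}\label{mono}
There are constants $C_0$ and $K_0$, independent of $R$, such that $F_R'\leqslant-\frac12Q_R$ for almost every $s$ at which $t\geqslant t_0$ and $K_0\lambda(t)\leqslant R\ell\leqslant r_0/(4N)$.
\end{lemma}

\begin{proof}
Note that $\chi=1$ on the support of $g_R$. By \eqref{aode}, \eqref{EY} and $HV=\tau[H]_y$,
\begin{align*}
F_R'&=3\beta a-3\beta C_0\ell^3-\int\chi HV^2-\beta\int g_RH(V+\beta y)\\
&=-Q_R+\beta\int(\chi-g_R')\,\tau[H]+(O(1)-3\beta C_0)\ell^3 .
\end{align*}
It suffices to bound the middle term by $\frac12Q_R+C\ell^3$. Put $r=R\ell$, $u(x)=rh(rx,t)$ and $b=\beta R^5$. Since $\chi-g'=\chi W$, the required bound, multiplied by $R^8$, reads
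\begin{equation}\label{goal}
b\int\chi W\tau[u]\leqslant\tfrac12Q+Cbr^3,\qquad
Q=\int\chi u(v+bg)^2+b^2\int g\,(x-g)u .
\end{equation}

Take $K_0=2\sqrt M/(\sigma\eps_1)$. By \eqref{sep}, Lemma \ref{trace} applies to $u(\pm x)$, and $u$ has mass at most $\eps_1$ on the support of $\chi W$. We treat the half line $x>0$; the other is the same. Let
$$
P=\int_{x>0}\chi W_1u'^2,\qquad G=\int_{-L^2}^{L^2}u(v+bx)^2 .
$$
Since $(\chi W)''\leqslant\eta\delta_1+W_2''+\chi''$ on $x>0$, identity \eqref{virial} gives
$$
\int_{x>0}\chi W\tau\leqslant-\frac32P+\frac12\int_{x>0}\chi W_1u^4+\frac\eta2u(1)^2
+\int_{x>0}\bigl(|W_2''|+|\chi''|\bigr)u^2 .
$$
By \eqref{GN}, the quartic term is at most $\frac12P+Cr^3$. The term with $\chi''$ is at most $Cr^3$, because $h$ is bounded on its support. Lemma \ref{trace} gives
$$
\eta\max_{[1,2]}u^2\leqslant P+C\eta G/b .
$$
As $W_1\geqslant\eta$ for $x\geqslant2$, we also have $\max_{[N,2N]}u^2\leqslant2u(2)^2+4NP/\eta$. Since $\int|W_2''|\leqslant C/(\eta N^2)$, the term with $W_2''$ is at most $\frac12P+\eta G/b$ when $N$ is large in terms of $\eta$. Adding these estimates, the multiples of $P$ cancel and
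$$
b\int\chi W\tau\leqslant C_2\eta G+Cbr^3
$$
with $C_2$ absolute and independent of $\eta$. On $[-L^2,L^2]$ we have $(x-g)^2\leqslant g\,(x-g)$, so $G\leqslant2Q$. Choosing $\eta\leqslant1/(4C_2)$ proves \eqref{goal}.
\end{proof}

\section{Infinite dissipation: self--similar blow up}

In this section $Y(T)=\infty$, and we prove Theorem \ref{T2}(A).

\subsection{Limits in similarity variables}

Choose $R_0\geqslant1$ with $K_0\lambda\leqslant R_0\ell$. For $R\geqslant R_0$ the function $F_R$ is bounded and, by Lemma \ref{mono}, eventually nonincreasing. It therefore has a limit, and
\begin{equation}\label{Qint}
\int^\infty Q_R\,ds<\infty\qquad(R\geqslant R_0).
\end{equation}

Let $s_n\to\infty$. Along a subsequence, $H(s_n)$ converges vaguely to a measure $\nu$. For $\phi\in C_c^1(-R,R)$ we have $|\frac d{ds}\int\phi H|\leqslant C\sqrt{Q_R}$, so the convergence is uniform for $s\in[s_n-1,s_n]$. The second term of $Q_R$ shows that $\nu$ vanishes on $\{R<|y|\leqslant NR\}$ for every $R\geqslant R_0$. Thus $\nu$ is supported in $[-R_0,R_0]$. Its mass is at least $M_0$ by \eqref{lower}, and at most $\mu(\{0\})=M_0$.

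For $R\geqslant R_0$, the definition of $F_R$ shows that $a(s)\to\alpha:=\beta\int\psi_R\,d\nu-F_R(\infty)$ uniformly on $[s_n-1,s_n]$. Integrating \eqref{aode} over this interval and using \eqref{Qint}, we find
\begin{equation}\label{alpha}
3\alpha=\beta\int y^2d\nu .
\end{equation}
Hence $F_R(\infty)=\beta\psi_R(0)M_0-\frac52\alpha$. So $\alpha$ does not depend on the sequence, and $a(s)\to\alpha$ as $s\to\infty$.

\begin{lemma}[Nondegeneracy]
$\alpha>0$.
\end{lemma}

\begin{proof}
Suppose that $\alpha=0$. By \eqref{alpha}, $H(s)\to M_0\delta_0$ vaguely. Therefore $F_R(s)\to\beta\psi_R(0)M_0$ for every $R>0$.

Since $a$ is eventually positive and tends to zero, there are $s_n\to\infty$ with $a_n:=a(s_n)=\max_{s\geqslant s_n}a(s)>0$. By \eqref{dyadic}, $\lambda\leqslant7\sqrt{a_n}\,\ell$ for $s\geqslant s_n$. Take $R_n=7K_0\sqrt{a_n}$. For large $n$, Lemma \ref{mono} applies with $R=R_n$ on all of $[s_n,\infty)$, and gives $F_{R_n}(s_n)\geqslant\beta\psi_{R_n}(0)M_0$. If $t_n$ is the time corresponding to $s_n$, this implies
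$$
a_n\Bigl(1-\frac{C_0}{Y(t_n)}\Bigr)\leqslant\beta\psi_1(0)R_n^2
\Bigl(\int_{|x|\leqslant2NR_n\ell(t_n)}h(x,t_n)\,dx-M_0\Bigr).
$$
The last bracket has nonpositive upper limit because $h(t_n)\rightharpoonup\mu$. As $R_n^2=49K_0^2a_n$ and $Y(t_n)\to\infty$, dividing by $a_n$ gives $1\leqslant0$.
\end{proof}

\subsection{Identification of the limits}

\begin{lemma}\label{ident}
Each limit $\nu$ has the form $U\,dy$ for a profile $U$ with $\E(U)=-\alpha$. Moreover, there are $s_n'\in[s_n-1,s_n]$ such that the functions $H(s_n')$ are uniformly Lipschitz on $[-4R_0,4R_0]$.
\end{lemma}

\begin{proof}
Let $R=9R_0$ and $I=[-R,R]$. By \eqref{Qint}, choose $s_n'$ so that $H_n=H(s_n')$ is admissible and $\int_IH_n\xi_n^2\to0$, where $\xi_n=v[H_n]+\beta y$. In particular, $D_I[H_n]$ is bounded. Write $\tau_n=\tau[H_n]$ and $k_n=k[H_n]$.

The masses in $[-R,-2R_0]$ and $[2R_0,R]$ tend to zero. By Lemma \ref{static}(a), each of these intervals contains points at which $\tau_n\to0$. Integrating $\tau_n'=H_n(\xi_n-\beta y)$, we obtain
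\begin{equation}\label{taun}
\tau_n(y)=-\beta\int_{-R}^yzH_n(z)\,dz+o(1)\quad\text{uniformly on }I,\qquad\int y\,d\nu=0 .
\end{equation}
Since $\alpha>0$, the convex hull $[y_-,y_+]$ of the support of $\nu$ satisfies $y_-<0<y_+$.

For small $\delta>0$, let $J_n\subset I$ be an interval that leaves mass exactly $\delta$ of $H_n$ on each side of it in $I$. For large $n$ it contains $[y_-/2,y_+/2]$. The main term in \eqref{taun} increases for $y<0$ and decreases for $y>0$. Evaluating it at the ends of $J_n$ shows that $\tau_n\geqslant c\delta$ on $J_n$. By \eqref{ids}, on $J_n$ we then have
$$
k_nH_n\geqslant c\delta,\qquad H_n^3\leqslant12k_n,\qquad
\bigl|(\sqrt{1+k_n})'\bigr|\leqslant C_\delta\sqrt{H_n}\,|\xi_n|+C .
$$
So $\sqrt{1+k_n}$ has bounded oscillation on $J_n$. If $K_n=\max_{J_n}k_n$ is large, it follows that $k_n\geqslant K_n/2$ on $J_n$. Testing $k_n=H_n''+\frac13H_n^3$ against a fixed bump function in $(y_-/2,y_+/2)$ then gives $K_n\leqslant CM(1+K_n^{2/3})$. Hence $K_n\leqslant C_\delta$, and $0<c_\delta\leqslant H_n\leqslant C_\delta$ on $J_n$.

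An atom of $\nu$ thus has mass at most $2\delta$ for every $\delta$, so there are none. Lemma \ref{static}(c) now shows that the $H_n$ are uniformly bounded and Lipschitz on $[-4R_0,4R_0]$. Therefore $\nu=U\,dy$ with $U$ continuous.

Each compact subinterval of $(y_-,y_+)$ lies in $J_n$ for small $\delta$ and large $n$. On it $U>0$ and $\xi_n\to0$ in $L^2$. Hence $H_n\to U$ in $C^2_{loc}(y_-,y_+)$, and for some constant $\kappa$
\begin{equation}\label{Uode}
U''+\tfrac13U^3=\kappa-\tfrac12\beta y^2\quad\text{on }(y_-,y_+).
\end{equation}
By \eqref{taun}, $\tau[U]\to0$ at $y_\pm$. Since $U(y_\pm)=0$ and $U''$ is bounded, $U'(y_\pm)=0$. So $U$ is a profile. Finally,
$-3\E(U)=\int\tau[U]=-\int y\,\tau[U]'=\beta\int y^2U=3\alpha$.
\end{proof}

By \eqref{nagy}, $M_0>M_c$.

\subsection{Strong convergence}

We show that $H(s_n)\to U$ in $H^1$. Since $\nu$ has no atoms, there is $r\leqslant R_0/2$ such that, for large $n$ and $s\in[s_n-1,s_n]$, every interval of length at most $4r$ in $[-3R_0,3R_0]$ carries mass at most $\eps_0$ of $H(s)$. Let $\ell_n$ be the value of $\ell$ at $s_n$. Apply Lemma \ref{epsreg}, between the times corresponding to $s_n'$ and $s_n$, to intervals of length $2r\ell_n$ centred in $\{|x|\leqslant2R_0\ell_n\}$. With Lemma \ref{ident}, this shows that $H(s_n)$ is bounded in $H^1(-2R_0,2R_0)$. It therefore converges to $U$ there, uniformly and weakly in $H^1$.

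By \eqref{EY}, $\int\chi e[H(s_n)]\to-\alpha=\E(U)$. By \eqref{sep}, we may use \eqref{GN} on each side of $[-2R_0,2R_0]$. At $s=s_n$ we obtain
$$
\frac12\int_{|y|<2R_0}H_y^2+\frac14\int_{|y|>2R_0}\chi H_y^2\leqslant\frac12\int U'^2+o(1).
$$
Weak lower semicontinuity now gives $\int\chi(H_y-U')^2\to0$. On $\{2R_0<|y|<r_0/\ell\}$ we have $\int|(H^{3/2})_y|\leqslant\frac32\sqrt M\|H_y\|_2\to0$. Hence $H\to0$ there uniformly and, the mass being bounded, in $L^2$.

Thus every sequence $s_n\to\infty$ has a subsequence along which $\|H(s_n)-U\|_{H^1(|y|<r_0/\ell)}\to0$ for some profile $U$. The set $\mathcal A$ of these profiles is the limit set of a continuous precompact curve in $C[-2R_0,2R_0]$, so it is compact and connected. The next lemma completes the proof of Theorem \ref{T2}(A).

\subsection{Uniqueness of the limit}

\begin{lemma}
A profile $U$ of mass $m\leqslant\frac65M_c$ is isolated, in the uniform norm, among the profiles of mass $m$.
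\end{lemma}

\begin{proof}
The tension of $U$ vanishes at $y_\pm$ and satisfies $\tau'=-\beta yU$. Hence $\int yU=0$, $y_-<0<y_+$, and $\tau>0$ on $(y_-,y_+)$. Since $U'''(y_\pm)=-\beta y_\pm\neq0$, the zeros at $y_\pm$ have order two or three. Consider the form
$$
B(\phi,\psi)=\int(\phi'\psi'-U^2\phi\psi)\quad\text{on }H_0^1(y_-,y_+).
$$

\emph{Step 1: $B$ is positive definite on a subspace of codimension two.} Let $\zeta(y)=\omega\int_{y_-}^yU$. The angle $\theta$ runs from $0$ to $\pi$, and $\theta'\leqslant\zeta'$ by \eqref{angle}. Thus $\pi\leqslant\omega m\leqslant\frac65\pi$ and $\zeta-\frac\pi5\leqslant\theta\leqslant\zeta$. Cut $[y_-,y_+]$ at the points where $\zeta=\frac{3\pi}8$ and $\zeta=\omega m-\frac{3\pi}8$. On each closed piece we find $\Phi>0$ with $\Phi''+U^2\Phi\leqslant0$. If $\phi$ vanishes at the two cuts, each piece then contributes at least $\int\Phi^2((\phi/\Phi)')^2$ to $B(\phi,\phi)$, which proves the claim.

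On the left piece take $\Phi=\cos\zeta-\frac38$, which is positive because $\cos\frac{3\pi}8>\frac38$. Since $\omega U'=\frac14U^2\cot\theta\geqslant\frac14U^2\cot\zeta$,
$$
\Phi''+U^2\Phi\leqslant\tfrac38U^2(\cos\zeta-1)\leqslant0 .
$$
The right piece is treated by reflection. On the middle piece $\frac\pi6<\theta<\frac{5\pi}6$, so $U'^2\leqslant U^4/2$. Also $|2\zeta-\omega m|\leqslant\frac{9\pi}{20}$ there. Hence $\Phi=U^{-1/2}\cos(2\zeta-\omega m)$ is positive, and
$$
\frac{\Phi''}\Phi=\frac{U'^2-\tau}{2U^2}+\frac{U^2}8-4\omega^2U^2\leqslant-\frac98U^2 .
$$

\emph{Step 2: the linearized problem has no kernel.} Suppose that
\begin{equation}\label{ker}
\phi''+U^2\phi=\text{const},\qquad\phi(y_\pm)=0,\qquad\int_{y_-}^{y_+}\phi=0 .
\end{equation}
The functions $\phi_1=U'$ and $\phi_2=(yU)'$ lie in $H_0^1$ and have mean zero. By \eqref{Uode},
$$
\phi_1''+U^2\phi_1=-\beta y,\qquad\phi_2''+U^2\phi_2=3\kappa-\tfrac52\beta y^2 .
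$$
Therefore $B(\phi_1,\phi_1)=-\beta m$, $B(\phi_1,\phi_2)=0$ and $B(\phi_2,\phi_2)=-5\beta\int y^2U$. Moreover $B(\phi,\cdot)$ vanishes on functions of mean zero. If $\phi\neq0$, then $B\leqslant0$ on a three--dimensional space, contrary to Step 1. So $\phi=0$.

\emph{Step 3: isolation.} Suppose that $U_n\neq U$ are profiles of mass $m$ converging uniformly to $U$, with constants $\kappa_n$ and endpoints $y_\pm^n$. Continue $U_n$ and $U$ beyond their supports as solutions of \eqref{Uode}; these solutions are global because $|\rho'|\leqslant|k|$. The equation near $y=0$ shows that
$$
0<\delta_n:=|U_n(0)-U(0)|+|U_n'(0)-U'(0)|+|\kappa_n-\kappa|\to0 .
$$
Hence the continued functions converge in $C^2_{loc}(\R)$. Since the zeros $y_\pm$ of the continuation of $U$ are isolated, $y_\pm^n\to y_\pm$. Along a subsequence, $\phi_n=(U_n-U)/\delta_n$ converges in $C^2_{loc}$ to a nonzero solution of $\phi''+U^2\phi=\text{const}$.

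At $y_\pm^n$ we have $U=-\delta_n\phi_n$ and $U'=-\delta_n\phi_n'=O(\delta_n)$. Near a zero of finite order, a function and its primitive are both small compared with its derivative. So $U(y_\pm^n)$ and $\int_{y_\pm}^{y_\pm^n}U$ are $o(\delta_n)$. The first estimate gives $\phi(y_\pm)=0$. The second, with the equality of masses, gives $\int_{y_-}^{y_+}\phi=0$. Thus $\phi$ solves \eqref{ker}, contradicting Step 2.
\end{proof}

\section{Finite dissipation: quantization of mass}

\subsection{Proof of Theorem \ref{T2}(B)}

Assume $Y(T)<\infty$. By the Cauchy--Schwarz inequality, $\lambda(t)=o(\sqrt{T-t})$. The concentration statement follows from \eqref{lower}.

Since $Y'$ is integrable, there are admissible times $t_n\to T$ with $(T-t_n)Y'(t_n)\to0$. Put $r_n=\sqrt{T-t_n}$ and $u_n(x)=r_nh(r_nx,t_n)$. Then $u_n\to M_0\delta_0$ vaguely, and Lemma \ref{static}(b) gives
\begin{equation}\label{smalltau}
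\sup_{|x|<r_0}|\tau[h(t_n)]|\leqslant C\bigl(1+\sqrt{Y'(t_n)}\bigr)=o(1/r_n).
\end{equation}
In particular $\tau[u_n]\to0$ uniformly on $[-2,2]$. Choose $\delta_n\to0$ so slowly that $\sup_{[-2,2]}|\tau[u_n]|=o(\delta_n^4)$ and $\int_{1<|x|<2}u_n<\delta_n$. There is an interval $I_n$, with $[-1,1]\subset I_n\subset[-2,2]$, at whose ends $u_n<\delta_n$.

Consider the components of $\{u_n>\delta_n\}\cap I_n$ on which $\max u_n\geqslant\sqrt{\delta_n}$. The rest of $I_n$ carries mass at most $4\sqrt{\delta_n}$. On such a component, \eqref{angle} gives $\theta'=\omega u_n(1+o(1))$ uniformly. So $\theta$ increases, and it equals $\pi/2$ at the maximum of $u_n$. Moreover
$$
(\log\sin\theta)'=\bigl(\tfrac32+o(1)\bigr)(\log u_n)' .
$$
It follows that $\sin\theta\leqslant\sqrt{\delta_n}$ at both ends. Thus $\theta$ increases by $\pi+o(1)$, and the component has mass $\pi/\omega+o(1)=M_c+o(1)$. The number of such components is therefore bounded, and $M_0$ is a multiple of $M_c$. \qed

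\subsection{Proof of Theorem \ref{T3}}

\begin{lemma}\label{remainder}
If (B) holds at every point of $S$, then $f\in H^1(\Omega)$, $f=0$ on $S$, and $\E(f)\leqslant\lim_{t\to T}\E(h(t))$.
\end{lemma}

\begin{proof}
Choose the times $t_n$ above simultaneously for all points of $S$. Write $h=h(t_n)$, $r=r_n$, $d=\operatorname{dist}(x,S)$ and
$$
w=\min\{1,(d-r)_+/(L^2r)\}.
$$
At each $x_j$, apply Lemma \ref{trace} to $u_n(\pm x)$ with $b=r^4(1+\sqrt{Y'(t_n)})=o(r^3)$. Its last term is at most $Cb$. In the original variables this gives, on each side of each $x_j$,
\begin{equation}\label{edge}
\frac1{L^2r}\max_{r\leqslant d\leqslant2r}h^2\leqslant\int_{r<d<L^2r}wh_x^2+o(1).
\end{equation}
By \eqref{smalltau}, $-3\E(h)=\int\tau=\int w\tau+o(1)$. The positive part of $w''$ consists of Dirac masses of size $1/(L^2r)$ at the points $x_j\pm r$. So \eqref{virial} and \eqref{edge} give
\begin{equation}\label{outer}
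\int wh_x^2+\frac12\int_{\{w=1\}}h_x^2\leqslant3\E(h)+\frac14\int wh^4+o(1).
\end{equation}
Using \eqref{GN} on each side of each $x_j$, and the boundedness of $h$ away from $S$, we have $\int wh^4\leqslant\int wh_x^2+C$. The energy is nonincreasing, so $\int wh_x^2\leqslant C$.

Since $w\geqslant L^{-2}$ where $d\geqslant2r$, this bound and \eqref{edge} yield $h\leqslant C\sqrt d$ on $\{d\geqslant r\}$. Hence $f$ tends to zero at $S$. By dominated convergence near $S$ and uniform convergence elsewhere, $\int wh^4\to\int f^4$. Letting $n\to\infty$ in \eqref{outer} gives $\frac32\int f_x^2\leqslant3\lim\E(h)+\frac14\int f^4$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose that (B) holds at every point of $S$. Then $\int f\leqslant M-M_c\leqslant M_c$. By Lemma \ref{remainder}, $f\in H^1$, $f$ has a zero and $\E(f)<0$. This contradicts \eqref{nagy}; on the circle, cut at the zero and extend $f$ by zero to the line.

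So (A) holds at some point, and that point carries mass greater than $M_c$. Every point of $S$ carries mass at least $M_c$ and $M\leqslant2M_c$, so there is no other.
\end{proof}

\appendix

\section{Proofs of A Priori Estimates}\label{app}

\begin{proof}[Proof of Lemma \ref{basic}]
(a) On a component of $\{u>0\}$ we have $\tau'=uv\in L^1$, so $\tau$ has a limit at each finite endpoint $x_0$. Since $u\in C^1$ is nonnegative, $u(x_0)=u'(x_0)=0$. A nonzero limit would give $|u''|\geqslant c/u\geqslant c/|x-x_0|$ near $x_0$, contrary to $u\in H^2$. So the limits vanish, and summing over components gives $\tau(x')-\tau(x)=\int_x^{x'}uv$.

(b) On $I$ we have $u''\geqslant\tau/u-u^3/4\geqslant-2K/A-A^3/4$. Apply Taylor's formula at $x_2$ and use $A|I|\leqslant2m_I$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{static}]
(a) Rescale to $|I|=1$. Let $m=m_I$ and suppose that $K=\inf_I|\tau|>0$. Then $u>0$ and $\tau$ has one sign on $I$.

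Suppose first that $\tau\leqslant-K$. Since $\tau=2u^{3/2}(\sqrt u)''+u^4/4$, the function $\sqrt u$ is concave, so $u\leqslant3m$. Then $-(\sqrt u)''\geqslant cKm^{-3/2}$, which forces $K\leqslant Cm^2$.

Now let $\tau\geqslant K$, and assume $K\geqslant(8m)^4$. The set $\{u<4m\}\cap I$ has measure at least $3/4$. On it $u''\geqslant K/(8m)$, so each of its components has length at most $16m/\sqrt K$. Between two components $u$ has a local maximum $A$, at which $A^4\geqslant4K$ and hence $A\geqslant8m$. By Lemma \ref{basic}(b) with $K=0$, the gap carries mass at least $1$. So there are at most $1+m$ components, and $\frac34\sqrt K\leqslant16m(1+m)$.

(b) By Lemma \ref{basic}(a), the oscillation of $\tau$ on an interval $J$ is at most $(m_JD_J)^{1/2}$. By (a), $\inf_I|\tau|\leqslant K_I:=C_M|I|^{-4}$. This proves the first bound.

For $K>K_I$, let $J$ be a component of $\{|\tau|>K\}\cap I$ that meets $\{|\tau|>2K\}$. It has an endpoint where $|\tau|=K$, so $K^2\leqslant m_JD_J$. By (a),
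$$
|J|\leqslant C_MK^{-1/4}m_J^{1/2}\leqslant C_MK^{-3/4}m_J^{3/4}D_J^{1/4}.
$$
Summing with H\"older's inequality gives $|\{|\tau|>2K\}\cap I|\leqslant C_MK^{-3/4}D_I^{1/4}$. Integrating in $K$,
$$
\int_I|\tau|\leqslant2K_I|I|+C_MD_I^{1/4}\sup_I|\tau|^{1/4}\leqslant C_M\Delta_I^3 .
$$

(c) Rescale to $\Delta=1$. Then $|I|\geqslant\frac13$, $D_{3I}\leqslant1$ and $|\tau|\leqslant C$ on $3I$. Each component of $3I\setminus\frac52I$ contains a point where $u\leqslant6$. If the maximum $A$ of $u$ between these points exceeds $12$, Lemma \ref{basic}(b) applies on an interval of length at most $1/A$. It gives $\frac12\leqslant\frac18+CA^{-4}$. So $u\leqslant C$ on $\frac52I$.

By the mean value theorem, each component of $\frac52I\setminus2I$ contains a point where $|u'|\leqslant C$. At a larger maximum of $|u'|$ between these points we have $u>0$ and $u''=0$, so $u'^2=\frac12u^4-2\tau\leqslant C$. Thus $|u'|\leqslant C$ on $2I$.

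Finally, take a cutoff $\phi$ supported in $2I$, equal to $1$ on $I$, with $\int|\phi'|=2$. Substituting $uu''=\tau+\frac12u'^2-\frac14u^4$ and integrating by parts,
$$
\int\phi uu''^2=\int\phi\,(u^3u'^2-uvu')-\int\phi'\bigl(\tau u'+\tfrac16u'^3-\tfrac14u^4u'\bigr)\leqslant C .
$$
The last assertion follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{energy}]
We need the following inequality of Bernis \cite{Bernis}, which we prove for admissible $u$:
\begin{equation}\label{bernis}
\int_{\{u>0\}}\Bigl(\frac{u'^6}{u^3}+\frac{u'^2u''^2}u\Bigr)\leqslant C\int_{\{u>0\}}uu'''^2 .
\end{equation}
For $\delta>0$ put $u_\delta=u+\delta$, $z=u/u_\delta$, $p=u'^3u_\delta^{-3/2}$ and $q=u'u''u_\delta^{-1/2}$. By Lemma \ref{basic}(a), we may test the identity $(uu''-\frac12u'^2)'=uu'''$ with $u'^3/u_\delta^2\in H^1$. This gives
$$
\int\bigl(3zq^2-(2z+\tfrac32)pq+p^2\bigr)\leqslant\|\sqrt u\,u'''\|_2\|p\|_2 .
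$$
Integrating the derivatives of $u'^5/u_\delta^2$ and $uu'^5/u_\delta^3$ gives $5\int pq=2\int p^2$ and $5\int zpq=\int(3z-1)p^2$. The left side therefore equals
$$
\int\Bigl(3z\bigl(q-\tfrac25p\bigr)^2+\frac{8-6z}{25}p^2\Bigr).
$$
Since $0\leqslant z\leqslant1$, Fatou's lemma gives \eqref{bernis} as $\delta\to0$.

Now let $\chi$ have compact support. Let $\gamma$ be smooth, with $\gamma=0$ on $[0,1]$ and $\gamma=1$ on $[2,\infty)$, and put $\Xi=\chi\gamma(h/\eps)$. The solution is smooth on the support of $\Xi$, so
$$
\frac d{dt}\int\Xi e=-\int hv\,(\Xi k+\Xi_xh_x)_x+\int hv\,\bigl(\chi\eps^{-1}\gamma'(h/\eps)e\bigr)_x .
$$
Integrate over $[t_1,t_2]\subset(0,T)$ and let $\eps\to0$. The terms with no derivative of $\gamma$ converge to those in \eqref{locen}. The others are supported in $\{\eps\leqslant h\leqslant2\eps\}\cap\operatorname{supp}\chi$ and are bounded by
$$
C\sqrt h\,|v|\,\bigl(1+h^{-3/2}|h_x|^3+h^{-1/2}|h_xh_{xx}|\bigr).
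$$
They tend to zero by \eqref{bernis} and dominated convergence. Since $h(t)\in H^1$ for every $t$, we also have $\int\Xi e\to\int\chi e$ at $t_1$ and $t_2$. A cutoff at infinity gives the result for general $\chi$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{epsreg}]
Translate and rescale to $I=(-1,1)$. Let $\chi\in C^2$ be even and nonincreasing in $|x|$, equal to $1$ on $I$ and to $(2-|x|)_+^9$ for $|x|\geqslant\frac32$. Cover $(-2,2)$ by Whitney intervals $I_i$ such that the intervals $3I_i\subset(-2,2)$ have bounded overlap and lengths comparable to their distance from $\pm2$. On $3I_i$, the function $\chi$ is comparable to $|I_i|^9$, while $|\chi'|\leqslant C|I_i|^8$ and $|\chi''|\leqslant C|I_i|^7$.

By Lemma \ref{static}(c) and Young's inequality, the last term of \eqref{locen} is bounded in absolute value by
$$
C\sum_i|I_i|^8\Delta_{3I_i}^7\leqslant\sum_i\bigl(\delta|I_i|^9D_{3I_i}+C_\delta|I_i|\bigr)\leqslant\frac12\int\chi hv^2+C
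$$
for a small absolute $\delta$. Integrate in time and use \eqref{GN} at time $t_2$.
\end{proof}

\end{document}
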